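\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\widehat{\mathbb{C}}}
\newcommand{\QS}{\operatorname{QS}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\len}{\operatorname{length}}

\begin{document}

\title{Existence, uniqueness and complexity of conformal welding}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the conformal weldings form a complete analytic, hence non-Borel, set of circle homeomorphisms, and that the conformally removable Jordan curves do not form a Borel set either. This answers questions of Bishop. We also determine how far quasisymmetry can be relaxed before this happens. Consider the homeomorphisms which, together with their inverses, have quasisymmetric distortion at scale $t$ bounded by a power of a given regular function $\rho(t)$. If $\int_0 dt/(t\log^2\rho(t))$ diverges, then each of them welds a unique curve, and this curve is removable. If the integral converges, then existence and uniqueness can both fail, and neither is described by a Borel condition.
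\end{abstract}

\maketitle

\section{Introduction}

Write $\D$ for the unit disk, $\T$ for its boundary and $\D^*$ for its exterior in the Riemann sphere $\Sph$. Let $\mathcal H$ be the space of orientation-preserving homeomorphisms of $\T$, with the uniform topology. If $f$ and $g$ map $\D$ and $\D^*$ conformally onto the two sides of a Jordan curve $\Gamma\subset\Sph$, then their boundary values define an element $h=g^{-1}\circ f$ of $\mathcal H$. We call $h$ a \textit{conformal welding} and say that it \textit{welds} $\Gamma$. The two basic problems of the subject are to decide whether a given $h$ welds a curve, and whether this curve is unique up to M\"obius transformations.

The classical existence theorems are stated in terms of the distortion
$$\rho_h(t):=\max\left\{\frac{|h(I)|}{|h(J)|}: I,J \text{ adjacent arcs},\ |I|=|J|=t\right\}\qquad(0<t\le 1/4),$$
where length is normalized so that $|\T|=1$. Pfluger \cite{PFL} proved that $h$ is a welding if it is quasisymmetric, that is, if $\rho_h$ is bounded. Lehto \cite{LEH} weakened the hypothesis to $\rho_h(t)=O(\log (1/t))$; see also David \cite{DAV}. On the other hand, one singular point is enough to prevent $h$ from being a welding (Oikawa \cite{OIK}, Vainio \cite{VAI}), while Bishop \cite{BIS2} showed that sufficiently singular homeomorphisms are always weldings.

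Uniqueness is tied to removability. A compact set $E\subset\Sph$ is \textit{conformally removable} if the only homeomorphisms of $\Sph$ that are conformal off $E$ are the M\"obius transformations. A removable curve is determined by its welding. Younsi \cite{YOU} showed that the usual argument for the converse is incorrect, by constructing a curve which is invariant under a non-M\"obius homeomorphism conformal off the curve. Rodriguez \cite{ROD2} has since studied non-uniqueness for flexible curves. Sufficient conditions for removability were found by Besicovitch \cite{BES} and by Jones and Smirnov \cite{JOS}, among others. Very recently Ntalampekos \cite{NTA}, relying on a result announced by OpenAI, characterized removable sets by means of the modulus of the paths that meet them in a countable set.

It is remarked in \cite{YOU} that a full description of the weldings is probably very hard to obtain. Descriptive set theory gives this remark a precise meaning. A criterion built by countably many operations from lengths of arcs, cross-ratios, capacities of compact sets and the like defines a Borel set. Bishop \cite{BIS3} proved that the removable \textit{compact sets} do not form a Borel set for the Hausdorff metric. His examples are products $K\times[0,1]$, which do not lie on any Jordan curve when $K$ is infinite, and he asked the following. The first part is also listed as open in \cite{ROD1}.

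\begin{question}
\label{ques}
Do the conformal weldings form a Borel subset of $\mathcal H$? Do the removable Jordan curves form a Borel set?
\end{question}

We show that both answers are negative. Recall that a subset $A$ of a Polish space is \textit{analytic} if it is a continuous image of a Borel set in a Polish space. It is \textit{complete analytic} if moreover every analytic subset of the Cantor set is the preimage of $A$ under a continuous map. Such a set is never Borel.

\begin{theorem}
\label{thmA}
The set of conformal weldings is complete analytic.
\end{theorem}

\begin{theorem}
\label{thmB}
The non-removable Jordan curves form a complete analytic set for the Hausdorff metric, and so do the Jordan curves which are not determined by their welding. Neither the removable curves nor the curves determined by their welding form a Borel set.
\end{theorem}

Quasisymmetric maps always weld a unique curve, so one may ask how far from quasisymmetry one has to go before these phenomena appear. There turns out to be an exact threshold, with no intermediate behavior.

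\begin{definition}
A \textit{gauge} is a nondecreasing function $\delta:[0,\infty)\to[1,\infty)$ such that $\delta(2s)/\delta(s)$ is bounded. We denote by $\QS(\delta)$ the set of $h\in\mathcal H$ for which there is a constant $C$ with
\begin{equation}
\label{eqQS}
\log\rho_h(t)+\log\rho_{h^{-1}}(t)\le C\,\delta(\log (1/t))\qquad(0<t\le1/4).
\end{equation}
\end{definition}

\begin{theorem}
\label{thmC}
Let $\delta$ be a gauge.
\begin{enumerate}[\rm(a)]
\item If $\int_0^\infty\delta(s)^{-2}\,ds=\infty$, then every $h\in\QS(\delta)$ welds a Jordan curve. This curve is conformally removable, hence unique up to M\"obius transformations.
\item If $\int_0^\infty\delta(s)^{-2}\,ds<\infty$, then the weldings in $\QS(\delta)$ form a complete analytic subset of $\mathcal H$. So do the elements of $\QS(\delta)$ which weld two M\"obius inequivalent curves, and those which weld a unique curve do not form a Borel set.
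\end{enumerate}
\end{theorem}

For example, distortion at most $\exp(C\log^\alpha(1/t))$ for $h$ and $h^{-1}$ guarantees existence and uniqueness when $\alpha\le1/2$, and guarantees neither when $\alpha>1/2$. Part (a) thus allows far more distortion than Lehto's theorem. The latter makes no assumption on $h^{-1}$, so neither result contains the other.

Several ideas in the proofs come from earlier work. Integrals like the one above, and the use of the type problem as an obstruction to welding, are familiar from the case of one singular point (\cite{OIK}, \cite{VAI}). Like Bishop \cite{BIS3}, we reduce matters to Hurewicz's theorem on uncountable compact sets. Our non-removable sets are products of the kind studied by Kaufman \cite{KAU} and Wu \cite{WU}.

We prove Theorem \ref{thmC}(a) in Section \ref{secpos}. Section \ref{sectype} produces totally disconnected sets across which the disk can be deformed into the plane. In Section \ref{seccurve} we pass curves through these sets while controlling their weldings. The remaining assertions are proved in Section \ref{secproof}, and Section \ref{secrem} lists some consequences and questions.

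\section{Existence and uniqueness when the integral diverges}
\label{secpos}

In this section $\int_0^\infty\delta^{-2}=\infty$ and $h\in\QS(\delta)$, and the letter $C$ stands for constants depending only on $h$ and $\delta$. Our plan is to enclose the curve in a chain of loops for which the sum of the squared lengths is small. This one estimate will give both existence and removability.

Using $x\mapsto e^{2\pi ix}$, lift $h$ to an increasing homeomorphism of $\R$ with $h(x+1)=h(x)+1$. If we put $\delta(s):=\delta(0)$ for $s<0$, then (\ref{eqQS}) holds for the lift and all $t>0$. For $0\le a\le1$ and a compact interval $I$, let
$$h_a(x):=(1-a)x+ah(x),\qquad \ell_a(I):=|h_a(I)|,\qquad D(I):=\log\frac1{\ell_0(I)\ell_1(I)}.$$
Since $\ell_a=(1-a)\ell_0+a\ell_1$, we have for all intervals $B,I$ and all $\lambda>0$
\begin{equation}
\label{eqconv}
\ell_a(B)\le\lambda\ell_a(I)\quad\Longrightarrow\quad\ell_k(B)\le\lambda\ell_k(I)\ \text{ for some }k\in\{0,1\}.
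\end{equation}

\begin{lemma}
\label{lemdoub}
Let $k\in\{0,1\}$, let $j\ge1$ be an integer, and let $I,B$ be intersecting intervals with $\ell_k(B)\le2^j\ell_k(I)$. Then
$$D(B)\ge D(I)-Cj\,\delta\big(\log (1/\ell_k(I))\big).$$
\end{lemma}

\begin{proof}
The hypothesis on $h$ is symmetric in $h$ and $h^{-1}$, so we may take $k=0$. Then $B$ lies in the concentric interval $3^{j+1}I$. Tripling an interval of length $t\ge|I|$ multiplies $\ell_0$ by $3$, and it multiplies $\ell_1$ by at most $1+2\rho_h(t)\le\exp(C\delta(\log(1/|I|)))$.
\end{proof}

If $h_a(I)=[u,v]$, the \textit{tent} $\Lambda_a(I)$ is the union of the two segments joining $u$ and $v$ to the point $(u+v)/2+i(v-u)/2$. Call a continuous function $G\ge0$ on the upper half-plane \textit{admissible} if it has period $1$, if $G^2$ is subharmonic, and if $\|G\|^2:=\int_0^1\int_0^1G^2\,dx\,dy<\infty$.

\begin{proposition}
\label{propkey}
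For each $\epsilon>0$ there is $\eta>0$ with the following property. Given $a_1,a_2\in[0,1]$ and admissible $G_1,G_2$, some interval of length one has a partition into intervals $I_i$ such that $\eta\le\ell_0(I_i)\le1/2$, $\ell_1(I_i)\le1/2$ and
$$\sum_{k=1}^2\sum_i\Big(\int_{\Lambda_{a_k}(I_i)}G_k\,|dz|\Big)^2\le\epsilon\,(\|G_1\|^2+\|G_2\|^2).$$
\end{proposition}

\begin{proof}
By uniform continuity of $h$ and $h^{-1}$, there is $s_0\ge1$ such that $D(J)\ge s_0$ implies $\ell_0(J),\ell_1(J)\le1/10$. Let $s\ge s_0$, and call $J$ an \textit{$s$-interval} if $D(J)=s$. In that case $\ell_0(J),\ell_1(J)\ge e^{-s}$.

Lay down consecutive $s$-intervals $J_1,J_2,\dots$ starting at $0$. In each $J_{2i}$ contained in $[0,1]$, choose a point uniformly at random, and repeat the chosen points with period $1$. They cut $\R$ into intervals, which we call \textit{gaps}. Each gap contains an $s$-interval and is covered by at most five $s$-intervals. Let the $I_i$ be the gaps in one period.

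Fix $a\in[0,1]$ and an admissible $G$. To a dyadic interval $I$ with $|I|\le1/2$ we attach the box $Q=I\times[|I|/2,|I|]$, and we set
$$e_Q:=|I|^2\max_QG^2,\qquad B_Q:=h_a^{-1}(5I),\qquad w_Q:=1+\frac{|D(B_Q)-s|}{\delta(s)}.$$
Let $\sum'$ denote summation over the boxes above $[0,1]$. By subharmonicity, $\sum'e_Q\le C\|G\|^2$. If a tent with base $[u,v]$ meets $Q$, then $v-u\ge|I|$, and $u$ or $v$ lies in $3I$. In particular, $Q$ meets the tents of at most five gaps.

We first claim that for every tent $\Lambda$,
\begin{equation}
\label{eqsum}
\sum_{Q\cap\Lambda\ne\emptyset}w_Q^{-2}\le C\delta(s).
\end{equation}
Indeed, if $u\in3I\cap3I'$ and $|I'|\le|I|/4$, then $5I'\subset5I$, so that $D(B_{Q'})\ge D(B_Q)+\log4$ by (\ref{eqconv}). Also, $u\in 3I$ for at most four $I$ of each length. Hence only boundedly many boxes in (\ref{eqsum}) can have $D(B_Q)$ in a given interval of length one, and the claim follows.

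Next, we claim that for every box $Q$,
\begin{equation}
\label{eqprob}
\mathbb P(Q\text{ meets the tent of some gap})\le Cw_Q^{-8}.
\end{equation}
Suppose first that $D(B_Q)\le s$ and that $Q$ meets the tent of a gap $H$. Then $B:=B_Q\cup H$ is an interval with $\ell_a(B)\le6\ell_a(H)$, so $B$ meets an $s$-interval $J$ with $\ell_a(B)\le30\ell_a(J)$. By (\ref{eqconv}) and Lemma \ref{lemdoub}, we get $D(B_Q)\ge D(B)\ge s-C\delta(s)$. Thus $w_Q\le C$, and (\ref{eqprob}) is trivial.

Suppose now that $D(B_Q)>s$. Then $B_Q$ contains no $s$-interval, so it meets at most one of the intervals in which the random points are chosen. If there is none, the probability is zero. Otherwise call this interval $J$, and let $j\ge1$ be the least integer with $|J|\le2^j|B_Q|$. The probability that $B_Q$ contains a chosen point is at most $2^{1-j}$. Since $|B_Q|\ge2^{-j}e^{-s}$, Lemma \ref{lemdoub} and the doubling property of $\delta$ give
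$$D(B_Q)-s\le Cj\,\delta(s+j)\le Cj^C\delta(s).$$
Hence $w_Q\le Cj^C$ and $2^{1-j}\le Cw_Q^{-8}$. This proves (\ref{eqprob}).

By the Cauchy--Schwarz inequality and (\ref{eqsum}),
$$\Big(\int_\Lambda G\,|dz|\Big)^2\le C\Big(\sum_{Q\cap\Lambda\neq\emptyset}e_Q^{1/2}\Big)^2\le C\delta(s)\sum_{Q\cap\Lambda\ne\emptyset}w_Q^2e_Q.$$
Summing over one period and using (\ref{eqprob}), we find
$$\mathbb E\sum_i\Big(\int_{\Lambda_a(I_i)}G\,|dz|\Big)^2\le R(s):=C\delta(s){\sum_Q}'w_Q^{-6}e_Q.$$

It remains to choose $s$. Let $\Sigma:=\{s\ge s_0:\delta(s)\le s^{3/4}\}$. Since $s^{-3/2}$ is integrable at infinity, $\int_\Sigma\delta^{-2}=\infty$. Moreover,
$$\int_\Sigma w_Q^{-6}\,\frac{ds}{\delta(s)}\le C$$
for every $Q$. To see this, note that $\delta(s)$ is comparable to the constant $\delta(D(B_Q))$ where $|D(B_Q)-s|\le s/2$, while $w_Q\ge s^{1/4}/2$ on the rest of $\Sigma$. Therefore $\int_\Sigma R\,\delta^{-2}\le C_0\|G\|^2$, with $C_0$ independent of $a$ and $G$.

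Take $s_1$ with $\int_{\Sigma\cap[s_0,s_1]}\delta^{-2}\ge C_0/\epsilon$. If $R_k$ corresponds to $(a_k,G_k)$, then $R_1(s)+R_2(s)\le\epsilon(\|G_1\|^2+\|G_2\|^2)$ for some $s\in[s_0,s_1]$. For this $s$, some choice of the random points gives the required partition, with $\eta=e^{-s_1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}(a)]
\textit{Existence.} We regard the maps $h_a$ also as elements of $\mathcal H$. For $0<a<1/2$, the homeomorphism $h_{1-a}\circ h_a^{-1}$ is bi-Lipschitz. By Pfluger's theorem, there are conformal maps $f_a,g_a$ onto the two sides of a Jordan curve such that
$$\gamma_a:=f_a\circ h_a=g_a\circ h_{1-a}\quad\text{on }\T.$$
Normalize them so that $g_a(z)=z+O(1/z)$ at infinity. Then $|f_a|\le2$ and $|g_a(z)-z|\le3$. The functions
$$G_1(z):=\Big|\frac{d}{dz}f_a(e^{2\pi iz})\Big|,\qquad G_2(z):=\Big|\frac{d}{d\bar z}g_a(e^{2\pi i\bar z})\Big|$$
are admissible, and by the area formula their norms are bounded independently of $a$.

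Apply Proposition \ref{propkey} with $a_1=a$ and $a_2=1-a$. The images of the two tents over $I_i$ form a Jordan curve of length at most $C\sqrt\epsilon$, and the closed region it bounds contains $\gamma_a(I_i)$. As $|I_i|\ge\eta$ and $\eta$ does not depend on $a$, the family $(\gamma_a)$ is equicontinuous.

Let $a\to0$ along a sequence for which $\gamma_a$ converges uniformly. By the maximum principle, $f_a\to f$ and $g_a\to g$ uniformly on $\overline\D$ and $\overline{\D^*}$, and $f=g\circ h$ on $\T$. The map $g$ is univalent by its normalization. Hence $f$ is nonconstant, and so it is univalent too. The homeomorphisms of $\Sph$ given for $\zeta\in\T$ by
$$F_a(r\zeta):=\begin{cases}f_a(rh_a(\zeta))&\text{if }r\le1,\\ g_a(rh_{1-a}(\zeta))&\text{if }r\ge1\end{cases}$$
converge uniformly to a surjection $F$ which is injective on $\D$ and on $\D^*$.

Suppose that $F(z)=F(z')$ with $z\ne z'$. The preimages under $F_a$ of the shortest arcs from $F_a(z)$ to $F_a(z')$ subconverge to a continuum through $z$ and $z'$ on which $F$ is constant. This continuum has at most two points off $\T$, so it contains an arc of $\T$. But $f$ cannot be constant on an arc. Thus $F$ is a homeomorphism, and $h$ welds the Jordan curve $\Gamma:=f(\T)$.

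\textit{Removability.} Let $\Phi$ be a homeomorphism of $\Sph$ conformal off $\Gamma$, normalized by $\Phi(\infty)=\infty$. Define $G_1,G_2$ as before, with $f_a$ and $g_a$ replaced by the $\C^2$-valued maps $(f,\Phi\circ f)$ and $(g,\Phi\circ g)$. Proposition \ref{propkey} with $a_1=0$ and $a_2=1$ yields disjoint Jordan domains $V_i$, whose closures meet $\Gamma$ and cover it, such that
$$\sum_i\big(\len(\partial V_i)^2+\len(\Phi(\partial V_i))^2\big)=O(\epsilon).$$
Fix $z\in\C\setminus\Gamma$ and $R>\max(2,|z|)$, and take $\epsilon$ so small that $\dist(z,V_i)\ge\dist(z,\Gamma)/2$ for all $i$. Cauchy's formula, applied on each side of the chain $\bigcup\overline{V_i}$, gives
$$\Phi(z)-\frac1{2\pi i}\int_{|\zeta|=R}\frac{\Phi(\zeta)}{\zeta-z}\,d\zeta=-\frac1{2\pi i}\sum_j\int_{\partial V_j}\frac{\Phi(\zeta)-\Phi(\zeta_j)}{\zeta-z}\,d\zeta,$$
where $\zeta_j\in\partial V_j$ is arbitrary. The right side is $O(\epsilon)$, so the left side vanishes. By continuity, $\Phi$ equals its Cauchy integral on all of $\{|z|<R\}$. It is therefore entire, and hence M\"obius.
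\end{proof}

\section{Homeomorphisms of the disk onto the plane}
\label{sectype}

Wu \cite{WU} proved that the product of any Cantor set with a sufficiently thick one is non-removable. We need a version of this in which the deformation is large enough to change the conformal type. In the spirit of \cite{KAU} and \cite{WU}, we average a map with a jump against a measure without atoms, which removes the jump. Injectivity survives because the maps we average are \textit{monotone}, meaning that
$$\re\big((\varphi(w)-\varphi(w'))\overline{(w-w')}\big)\ge0\quad\text{for all }w,w'.$$
In the next lemma, $ze^{p(z)}$ is the classical starlike function attached to an equilibrium measure.

\begin{lemma}
\label{lemp}
For each $L>0$ there are a nowhere dense compact set $F\subset\T$ and a bounded holomorphic function $p$ on $\C\setminus F$ such that
\begin{enumerate}[\rm(i)]
\item $|p(z)|\le-2\log(1-|z|)$ and $\re p(z)\ge-2\log2$ for $|z|<1$;
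\item $\re p(z)\ge2L$ for $|z|>1$;
\item $w\mapsto w+p(e^w)$ is monotone on $\{\re w\ne0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking very short arcs around a dense sequence, we find a dense open set $O\subset\T$ whose compact subsets have logarithmic capacity at most $e^{-L}$. Let $F:=\T\setminus O$. Let $O_j\subset O$ be increasing finite unions of closed arcs whose interiors exhaust $O$, and let $\mu_j$ and $L_j$ be the equilibrium measure and the Robin constant of $O_j$. Then $L_j$ decreases to some $L_\infty\ge L$. Put
$$p_j(z):=-2\int\log(1-\bar\zeta z)\,d\mu_j(\zeta)\qquad(z\in\D).$$
This function satisfies (i), as well as $|\operatorname{Im}p_j|\le\pi$ and
$$\re(1+zp_j'(z))=\int\re\frac{1+\bar\zeta z}{1-\bar\zeta z}\,d\mu_j(\zeta)\ge0.$$
By Frostman's theorem, $\re p_j\le2L_j$, with boundary value $2L_j$ on $O_j$. Hence $p_j$ continues across the interior of $O_j$ by the formula $p_j(z)=4L_j-\overline{p_j(1/\bar z)}$. The continued functions are uniformly bounded, so a subsequence converges on $\C\setminus F$ to a function $p$ satisfying (i) and (ii).

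To prove (iii), let $\varphi(w):=w+p(e^w)-2L_\infty$. Then $\varphi(-\bar w)=-\overline{\varphi(w)}$. Also $\re\varphi\le0$ in the left half-plane, and $\re\varphi'\ge0$ in both half-planes. Integrating along segments shows that $\varphi$ is monotone in each half-plane. At almost every point of the imaginary axis, $\varphi$ has nontangential limits $\varphi_-$ from the left and $\varphi_+$ from the right, and $\varphi_+-\varphi_-=-2\re\varphi_-\ge0$. If $\re w'<0<\re w$ and the segment $[w',w]$ passes through such a point, then
$$\re\big((\varphi(w)-\varphi(w'))\overline{(w-w')}\big)\ge(\varphi_+-\varphi_-)\re(w-w')\ge0.$$
The remaining pairs follow by continuity.
\end{proof}

For $n\ge1$, let $F_n$ and $p_n$ be given by Lemma \ref{lemp} with $L=2^n$. Let $\mathcal C\subset[0,1]$ be the Cantor set, and let $\mathcal K$ be the space of its nonempty compact subsets. Define
$$r_n(t):=1-2^{-n}+2^{-n-2}t,\qquad E_n(K):=\{r_n(t)\zeta:t\in K,\ \zeta\in F_n\}\quad(K\in\mathcal K).$$
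The sets $E_n(K)$ are compact and totally disconnected, and they lie in disjoint annuli tending to $\T$.

\begin{proposition}
\label{proptype}
Let $K\in\mathcal K$ be uncountable.
\begin{enumerate}[\rm(i)]
\item There is a homeomorphism of $\D$ onto $\C$ which is conformal off $\bigcup_nE_n(K)$.
\item There are homeomorphisms $\Phi_\tau$ of $\Sph$, $0\le\tau\le1/2$, conformal off $E_1(K)$, such that $\Phi_\tau\circ\Phi_{\tau'}^{-1}$ is not M\"obius for $\tau\ne\tau'$.
\end{enumerate}
\end{proposition}

\begin{proof}
The set $K$ carries a probability measure $\nu$ without atoms. Let
$$P_n(z):=\int p_n(z/r_n(t))\,d\nu(t).$$
For a given $z$, we have $|z|\neq r_n(t)$ for $\nu$-almost every $t$. By dominated convergence, $P_n$ is bounded and continuous on $\C$. It is holomorphic off $E_n(K)$, and $w+P_n(e^w)$ is monotone on $\C$.

Let $P:=\sum_{n\ge1}2^{-n-1}P_n$. This series converges locally uniformly in $\D$ by Lemma \ref{lemp}(i). The map $\Psi(w):=w+P(e^w)$ is the sum of $w/2$ and a monotone map, so it is injective on the left half-plane. Since $\Psi(w+2\pi i)=\Psi(w)+2\pi i$, it follows that $\Phi(z):=ze^{P(z)}$ is injective on $\D$. If $|z|>r_N(1)$, then Lemma \ref{lemp} gives $\re P(z)\ge N-\log2$. Thus $\Phi:\D\to\C$ is proper. Its image is closed, and it is open by invariance of domain. This proves (i).

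The same argument shows that $\Phi_\tau(z):=ze^{\tau P_1(z)}$ is a homeomorphism of $\Sph$. These maps are distinct, fix $0$ and $\infty$, and have derivative $1$ at $0$. This proves (ii).
\end{proof}

\section{Spiralling curves through a totally disconnected set}
\label{seccurve}

In this section $\delta$ is a gauge with $\int_0^\infty\delta^{-2}<\infty$. Let $U$ be either $\D$ or $\C$, and let $X=U\cup\{*\}$ be its one-point compactification. In both cases $X$ is a topological sphere, on which we fix a metric.

\begin{proposition}
\label{propcurve}
Let $Z\subset X$ be compact and totally disconnected. To each compact set $E$ with $*\in E\subset Z$ one can assign a Jordan curve $\Gamma_E\subset X$, and conformal maps $f_E,g_E$ of $\D,\D^*$ onto its two sides, so that the following hold.
\begin{enumerate}[\rm(i)]
\item $\Gamma_E$ contains $E$, and $\Gamma_E\setminus E$ is locally a piecewise smooth arc, with infinitely many corners in all.
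\item $f_E$ and $g_E$ extend to homeomorphisms onto the closures of the sides in $X$, so that $h_E:=g_E^{-1}\circ f_E$ belongs to $\mathcal H$.
\item $\Gamma_E$ and $h_E$ depend continuously on $E$.
\item $h_E\in\QS(\delta)$.
\end{enumerate}
\end{proposition}

The difficulty lies in (iv), since we have no control on the geometry of $Z$. We deal with it by making the curve wind many times before each new stage of its approach to $Z$. The next stage is then seen at such a small scale on the circle that its distortion is harmless. One turn of a spiral of pitch $w$ causes distortion about $e^{1/w}$, and it increases $s=\log(1/t)$ by about $1/w$. With $w=1/\delta(s)$, the total width of the spiral is about $\int\delta^{-2}$. We can therefore reach arbitrarily small scales within a prescribed annulus. The next lemma fixes the number $N_m$ of turns of pitch $2^{-m}$.

\begin{lemma}
\label{lemN}
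There are integers $N_m\ge m$ with $\sum_{m\ge1}N_m2^{-m}<\infty$ and $2^{-m}\delta(N_m2^m)\to\infty$.
\end{lemma}

\begin{proof}
Let $\sigma_m:=\inf\{s:\delta(s)\ge2^m\}$. Then
$$\sum_m4^{-m}\sigma_m=\int_0^\infty\sum_{2^m>\delta(s)}4^{-m}\,ds\le\frac43\int_0^\infty\delta^{-2}<\infty.$$
Hence $\sum_m4^{-m}\sigma_{m+j_m}<\infty$ if the integers $j_m$ tend to infinity slowly enough. Take $N_m:=m+\lceil2^{-m}\sigma_{m+j_m}\rceil$, so that $\delta(N_m2^m)\ge2^{m+j_m}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propcurve}]
\textit{Step 1: the curve.} Since $Z$ is totally disconnected, there are finite families $\mathcal D_n$, $n\ge1$, of disjoint closed topological disks in $X$, bounded by smooth curves in $U$, with the following properties. The disks of $\mathcal D_n$ meet $Z$, their interiors cover $Z$, and their diameters tend to $0$ as $n\to\infty$. Each disk of $\mathcal D_{n+1}$ lies in the interior of a disk of $\mathcal D_n$, of which we call it a \textit{child}.

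Choose pairwise disjoint thin \textit{collars} in $U\setminus Z$ around the boundaries of all the disks. The collar of $\Delta$ has smooth coordinates $(\theta,r)\in(\R/\Z)\times[-1,1]$, in which $\Delta$ corresponds to $r\ge0$. Mark the points $\theta=0$ and $\theta=1/2$ on both edges of each collar. We now fix, independently of $E$, the following smooth arcs.
\begin{itemize}
\item For each disk $\Delta$, a \textit{tour}. It consists of disjoint arcs in the region between the collar of $\Delta$ and the collars of its children. They lead from one inner marked point of $\Delta$ to an outer marked point of the first child, from the other outer marked point of that child to the second child, and so on, ending at the other inner marked point of $\Delta$.
\item For each disk $\Delta$, a \textit{shortcut}. It is a single arc joining the two inner marked points of $\Delta$ inside the inner edge of its collar.
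\item Disjoint \textit{outer arcs}, lying outside the disks of $\mathcal D_1$ and their collars, which join the outer marked points of these collars cyclically.
\end{itemize}
All the arcs are chosen to continue the segments $\theta=0$ and $\theta=1/2$ smoothly.

Let $m_1<m_2<\cdots$ be positive integers with $\sum_{m\ge m_1}N_m2^{-m}\le1/2$. Each $m_n$ will be required to exceed a bound that depends neither on $E$ nor on the other $m_k$. Let $\Theta_n$ be the continuous function on $[-1,1]$ which vanishes for $r\le0$, then has slope $2^m$ on an interval of length $N_m2^{-m}$ for $m=m_n,\dots,m_{n+1}-1$ in turn, and is constant afterwards. It equals an integer on $[1/2,1]$.

Call a disk \textit{active} if it meets $E$. The curve $\Gamma=\Gamma_E$ is the union of $E$, the outer arcs, and the following pieces. For an active $\Delta\in\mathcal D_n$, take the two strands $\theta=\Theta_n(r)$ and $\theta=\Theta_n(r)+1/2$ in its collar, together with its tour. For an inactive disk which belongs to $\mathcal D_1$ or is a child of an active disk, take the segments $\theta=0$ and $\theta=1/2$ in its collar, together with its shortcut.

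If we stop the construction by treating all disks of $\mathcal D_n$ as inactive, we obtain a Jordan curve. Passing from $n$ to $n+1$ replaces one crosscut of each active disk of $\mathcal D_n$ by another. Parametrize these curves consistently, so that those crosscuts correspond to intervals of length at most $2^{-n}$. The parametrizations converge uniformly, and the limit is injective because the disks of each $\mathcal D_n$ are disjoint. So $\Gamma$ is a Jordan curve, and (i) holds.

Fix points $q_1,q_2$ close to an outer arc and on opposite sides of it, and let $\Omega_k\subset U$ be the side of $\Gamma$ containing $q_k$. We take $f_E(z)$ and $g_E(1/z)$ to be the Riemann maps of $\D$ onto $\Omega_1$ and $\Omega_2$ which send $0$ to $q_1$ and $q_2$ with positive derivative.

\medskip
\textit{Step 2: local geometry.} Cut the twisted part of the collar of an active $\Delta\in\mathcal D_n$ along the circles on which $\Theta_n$ is an integer. This gives closed \textit{rings} of \textit{generation} $n$. Those of width $2^{-m}$ in the coordinate $r$ are said to have \textit{index} $m$, and there are $N_m$ of them in the collar. The closed region between the last ring of $\Delta$ and the active children of $\Delta$ is a \textit{room} of generation $n$ and index $m_{n+1}$. The closed region outside the active disks of $\mathcal D_1$ is the room of generation $0$ and index $m_1$. Rings and rooms are called \textit{cells}. The cells cover $U\setminus E$, their adjacency graph is a tree, and the indices of adjacent cells differ by at most one.

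From now on, $C_n$ denotes constants which may change from line to line and may depend on $n$, on $\delta$ and on the fixed disks, collars and arcs, \textit{but not on $E$ or on the sequence $(m_k)$}. A cell of generation $n$ and index $m$ has the following properties, for some $b_n>0$ with the same dependence.
\begin{enumerate}[\rm(A)]
\item For each $\xi\in\Gamma$ in the cell, there is a $C_n$-bi-Lipschitz chart $\chi_\xi$ of $\{|w|<2b_n2^{-m}\}$ into $U$ such that $\chi_\xi(0)=\xi$ and $\chi_\xi^{-1}(\Gamma)$ is the real diameter.
\item Let $\xi^{(k)}$ be the one of the points $\chi_\xi(\pm ib_n2^{-m})$ which lies in $\Omega_k$. For $\xi,\zeta\in\Gamma$ in the cell, the hyperbolic distance in $\Omega_k$ between $\xi^{(k)}$ and $\zeta^{(k)}$ is at most $C_n2^m$.
\item If the cell is a ring, then each path in $\Omega_k$ that crosses it has Euclidean length at least $1/C_n$ and hyperbolic length at least $2^m/C_n$. The family of these paths has modulus at most $C_n2^{-m}$.
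\end{enumerate}

For (A), note that the collar coordinates are $C_n$-bi-Lipschitz. In these coordinates, successive turns of the strands are at distance comparable to $2^{-m}$, and the corners have angles at least $\pi/2$. Away from the rings, $\Gamma$ consists of arcs from a fixed finite list.

For (B), the charts in (A) allow us to move along an arc of $\Gamma$ in steps of length $2^{-m}/C_n$, each of which moves $\xi^{(k)}$ a hyperbolic distance at most $C_n$. The length of $\Gamma$ in the cell is at most $C_n$, so it only remains to pass between the different arcs of $\Gamma$ in the cell. In a ring, we cross from one strand to the other along a segment $\theta=1/4$ or $\theta=3/4$, one of which lies in $\Omega_k$. This costs at most $C_n$. In a room, consecutive arcs are joined by the two halves of a circle $r=3/4$ or $r=-1/2$ in one of the collars. One half lies in $\Omega_k$, and following it costs at most $C_nm$.

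For (C), observe that along a crossing path $\theta-\Theta_n(r)$ stays in an interval of length $1/2$, while $\Theta_n(r)$ changes by $1$. So $\theta$ changes by at least $1/2$, which gives the first bound. The other two follow because the ring lies within $C_n2^{-m}$ of $\Gamma$ and has area at most $C_n2^{-m}$.

\medskip
\textit{Step 3: proof of (ii) and (iii).} The map $f_E^{-1}$ extends continuously and locally injectively to $\Gamma\setminus E$, by Carath\'eodory's theorem. Let $\xi\in E$, let $\Delta\in\mathcal D_n$ contain $\xi$, and let $W_n$ be the part of $\Omega_1\cap\Delta$ cut off by the circle $r=3/4$. This set is connected, since the circle meets $\Omega_1$ in a single crosscut. By (C), the paths in $\Omega_1$ from a fixed small disk about $q_1$ to $W_n$ have modulus at most $C_n2^{-m_n}$, which is less than $1/n$ if $m_n$ is large. Hence the diameter of $f_E^{-1}(W_n)$ tends to $0$, and $f_E^{-1}$ extends continuously to $\xi$.

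We now have a continuous map between closed disks which is a homeomorphism between their interiors. Its fibers on the boundary are therefore connected. No arc is collapsed, because $\Gamma\setminus E$ is dense in $\Gamma$, so the map is a homeomorphism. The same applies to $g_E$, and (ii) follows.

Suppose that $E_j\to E$. Each disk meets $Z$ in a relatively open and closed set. So for every $n$ and all large $j$, the sets $E_j$ and $E$ have the same active disks in $\mathcal D_1,\dots,\mathcal D_n$, and the two curves agree outside the active disks of $\mathcal D_n$. Thus $\Gamma_{E_j}\to\Gamma_E$, and the conformal maps converge by the kernel theorem. Near any $\xi\in\Gamma_E\setminus E$ the domains eventually coincide, so $f_{E_j}^{-1}(\xi)\to f_E^{-1}(\xi)$ and $g_{E_j}^{-1}(\xi)\to g_E^{-1}(\xi)$. These points are dense in $\T$ and the maps $h_{E_j}$ preserve cyclic order. Hence $h_{E_j}\to h_E$ uniformly.

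\medskip
\textit{Step 4: proof of (iv).} The two sides play the same role, so it suffices to estimate $\rho_{h_E}(t)$ for small $t$. Let $I_1,I_2$ be adjacent arcs of length $t$ with common endpoint $x$, and split the rest of $\T$ at $-x$ into arcs $I_3,I_4$. Put $\alpha_j:=f_E(I_j)$, $z:=f_E((1-t)x)$ and $d:=\dist(z,\partial\Omega_1)$. Seen from $z$, each $\alpha_j$ has harmonic measure at least an absolute constant $c>0$. Let $z$ lie in a cell of generation $n$ and index $m$, so that $d\le C_n$. We claim that
\begin{equation}
\label{eqharm}
\omega(z^*,\alpha_j,\Omega_2)\ge\exp(-C_n2^m)\qquad(j=1,2,3,4)
\end{equation}
for some $z^*\in\Omega_2$, where $\omega$ denotes harmonic measure.

A boundary arc of harmonic measure at least $c$ can be reached from $z$ by a path in $\Omega_1$ of length at most $Ad$, where $A$ depends only on $c$ \cite[Corollary 4.18]{POM}. Let $\xi_j\in\alpha_j$ be the endpoint of such a path. By (C), the path crosses at most $C_n$ rings of generation at most $n+1$. An active collar of generation $n+1$ contains at least $m_{n+1}$ rings, so the path cannot cross all of them if $m_{n+1}$ is large. It follows that $\xi_j\notin E$, and that the cell of $\xi_j$ is joined to that of $z$ by a chain of at most $C_n$ cells. These cells have generation at most $n+1$ and index within $C_n$ of $m$.

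Let $\varrho:=\min(d,2^{-m})/C_n$, with a large constant. By Beurling's estimate, the arc $\chi_{\xi_j}([-\varrho,\varrho])$ has harmonic measure less than $c$ from $z$, so it does not contain $\alpha_j$. Hence $\alpha_j$ contains $\chi_{\xi_j}([0,\varrho])$ or $\chi_{\xi_j}([-\varrho,0])$. If $z_j$ is the one of the points $\chi_{\xi_j}(\pm i\varrho)$ which lies in $\Omega_2$, then (A) gives
$$\omega(z_j,\alpha_j,\Omega_2)\ge1/C_n.$$

There are two cases. If $2^md$ is smaller than a suitable constant $1/C_n$, then all the $z_j$ lie well inside the chart at $\xi_1$. They are within $C_nd$ of each other and at distance at least $d/C_n$ from $\Gamma$, so their mutual hyperbolic distances are at most $C_n$. Otherwise $\varrho\ge2^{-m}/C_n$, and $z_j$ is within hyperbolic distance $C_n$ of $\xi_j^{(2)}$. Adjacent cells share a point of $\Gamma$, so we can apply (B) along the chains of cells, and the mutual distances are at most $C_n2^m$. In both cases Harnack's inequality gives (\ref{eqharm}) with $z^*=z_1$.

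By (\ref{eqharm}), some M\"obius transformation preserving $\T$ takes the four arcs $h_E(I_j)$ to arcs of length at least $\exp(-C_n2^m)$. The cross-ratio of their endpoints therefore has modulus between $\exp(-C_n2^m)$ and $\exp(C_n2^m)$. For small $t$, the distance from $h_E(-x)$ to $h_E(I_1\cup I_2)$ is bounded below independently of $x$. Consequently
\begin{equation}
\label{eqratio}
\left|\log\frac{|h_E(I_1)|}{|h_E(I_2)|}\right|\le C+C_n2^m,
\end{equation}
where $C$ depends only on $h_E$.

If $n\le1$, then $m\le m_2$, and the right side is bounded. If $n\ge2$, then every path in $\Omega_1$ from $q_1$ to $z$ crosses $N_{m-1}$ rings of index $m-1$. The hyperbolic distance between these points is at most $\log(2/t)$, so (C) and the doubling property of $\delta$ give
$$\delta(\log(1/t))\ge\delta(N_{m-1}2^{m-1})/C_n.$$
Since $m\ge m_n$, Lemma \ref{lemN} shows that this exceeds the term $C_n2^m$ in (\ref{eqratio}) once $m_n$ is large enough. Hence $\log\rho_{h_E}(t)=O(\delta(\log(1/t)))$, as required.
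\end{proof}

\section{Complexity of weldings and of removable curves}
\label{secproof}

We use two classical theorems. By Hurewicz's theorem, the uncountable sets form a complete analytic subset of $\mathcal K$ \cite[Theorem 27.5]{KEC}. By Besicovitch's theorem \cite{BES}, a function continuous on a planar domain and holomorphic off a relatively closed set of $\sigma$-finite length is holomorphic on the whole domain.

\begin{proof}[Proof of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}(b)]
Let $\delta$ be a gauge with $\int_0^\infty\delta^{-2}<\infty$. For the first two theorems one may take $\delta(s)=1+s$.

\textit{The sets are analytic.} Let $\mathcal P$ be the set of pairs $(f,g)$ of continuous injections of $\overline\D$ and $\overline{\D^*}$ into $\Sph$, conformal in the interiors, whose images cover $\Sph$ and which satisfy $f(\T)=g(\T)$. This is a $G_\delta$ set for uniform convergence, hence a Polish space, and both $g^{-1}\circ f$ and $f(\T)$ depend continuously on $(f,g)$. So the weldings form an analytic set.

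A curve is non-removable precisely when it comes from a pair in $\mathcal P$ having the same welding as some M\"obius inequivalent pair. Non-uniqueness is expressed in the same way, with inequivalent curves in place of inequivalent pairs. The M\"obius group is $\sigma$-compact, so both equivalence relations are $F_\sigma$. The set $\QS(\delta)$ is also $F_\sigma$. Hence all the sets claimed to be complete analytic are analytic.

\textit{Existence.} Apply Proposition \ref{propcurve} with $U=\D$ and $Z=E(\mathcal C)$, where
$$E(K):=\{*\}\cup\bigcup_{n\ge1}E_n(K).$$
We obtain a continuous map $K\mapsto h_{E(K)}$ from $\mathcal K$ to $\QS(\delta)$. We claim that $h_{E(K)}$ is a welding if and only if $K$ is uncountable. Write $E=E(K)$.

If $K$ is uncountable, then the map of Proposition \ref{proptype}(i) extends to a homeomorphism $\Phi:X\to\Sph$ which is conformal off $\Gamma_E$. The maps $\Phi\circ f_E$ and $\Phi\circ g_E$ show that $h_E$ welds the Jordan curve $\Phi(\Gamma_E)$.

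Suppose that $K$ is countable and that $h_E=g^{-1}\circ f$ with $(f,g)\in\mathcal P$. Then $f\circ f_E^{-1}$ and $g\circ g_E^{-1}$ agree on $\Gamma_E$, and they define a homeomorphism $\Phi:X\to\Sph$ which is conformal off $\Gamma_E$. We may assume that $\Phi(*)=\infty$. The set $\Gamma_E\cap\D$ is covered by countably many smooth arcs and circles. By Besicovitch's theorem, $\Phi$ maps $\D$ conformally onto $\C$, which contradicts Liouville's theorem.

The claim and Hurewicz's theorem give Theorem \ref{thmA} and the first assertion of Theorem \ref{thmC}(b).

\textit{Uniqueness and removability.} Now apply Proposition \ref{propcurve} with $U=\C$, so that $X=\Sph$, and with $Z=\{\infty\}\cup E_1(\mathcal C)$. Let $\Gamma^K$ and $h^K$ be the curve and the homeomorphism assigned to $\{\infty\}\cup E_1(K)$. Both depend continuously on $K$, and $h^K\in\QS(\delta)$ welds $\Gamma^K$.

If $K$ is countable, then $\Gamma^K$ has $\sigma$-finite length. It is thus removable and determined by its welding.

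If $K$ is uncountable, then the maps $\Phi_\tau$ of Proposition \ref{proptype}(ii) show that $\Gamma^K$ is not removable, and $h^K$ welds all the curves $\Phi_\tau(\Gamma^K)$. In view of the example in \cite{YOU}, we must still check that one of these is not a M\"obius image of $\Gamma^K$. Suppose that $\Phi_\tau(\Gamma^K)=T_\tau(\Gamma^K)$ for every $\tau$, with $T_\tau$ M\"obius. Then the maps $T_\tau^{-1}\circ\Phi_\tau$ are distinct and preserve $\Gamma^K$. Fix three corners of $\Gamma^K$ outside $E_1(K)$. Each of the maps is conformal near these points, so it sends them to corners. A curve has only countably many corners, so two of the maps agree at all three points. Composing one with the inverse of the other gives a conformal automorphism of each side of $\Gamma^K$ which fixes three boundary points. Hence the two maps coincide, a contradiction.

Thus $\Gamma^K$ is removable if and only if $h^K$ welds a unique curve, and this happens if and only if $K$ is countable. All the remaining assertions now follow from Hurewicz's theorem.
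\end{proof}

\section{Concluding remarks}
\label{secrem}

Our results do not exclude criteria which quantify over functions or path families, such as the one in \cite{NTA}. They do limit what any Borel construction or criterion can achieve.

\begin{corollary}
No Borel map from $\mathcal H$ to $\mathcal P$ assigns to every conformal welding $h$ a pair $(f,g)$ with $h=g^{-1}\circ f$. Moreover, every Borel family of removable Jordan curves omits some curve of $\sigma$-finite length.
\end{corollary}

\begin{proof}
The set of $h$ for which a given Borel map returns a solution is Borel, so it is not the set of all weldings. Likewise, the set of $K$ for which $\Gamma^K$ belongs to a given Borel family of removable curves is Borel and consists of countable sets. It must therefore omit some countable $K$.
\end{proof}

In particular, no sequence of approximate solutions depending continuously on $h$ can converge to a solution whenever one exists.

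The weldings used to prove Theorem \ref{thmA} exist only because a certain set is non-removable. We do not know whether this is essential.

\begin{question}
Is there a Borel set of conformal weldings which contains the welding of every removable curve?
\end{question}

Finally, Theorem \ref{thmC}(a) applies whenever $h$ and $h^{-1}$ have modulus of continuity $t\exp(C\delta(\log(1/t)))$ with $\int_0^\infty\delta^{-2}=\infty$. The construction of Section \ref{seccurve} controls only the ratios of adjacent arcs, which leaves the following problem.

\begin{question}
Does Theorem \ref{thmC}(b) remain true when $\QS(\delta)$ is replaced by the class of $h$ such that $h$ and $h^{-1}$ have modulus of continuity $t\exp(C\delta(\log(1/t)))$?
\end{question}

\end{document}
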